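# Chains of nodal plane curves and rational curves on quintic threefolds

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $X$ be a smooth quintic threefold in $\mathbb P^4$ over an algebraically closed field of characteristic zero. Call a rational curve in $X$ *rigid* if its normalization is an immersion with normal bundle $\mathcal O(-1)^{\oplus2}$. On a very general complex $X$, Clemens [Cl] found rigid curves of infinitely many degrees and Katz [K] found one of every degree. Mirror symmetry [COGP] suggests that there are far more, since the virtual number of rational curves of degree $d$ grows exponentially with $d$.

Much less is known when $X$ is given in advance. Each degree excludes a closed set of quintics, and these countably many sets might contain every quintic defined over a number field. The curves on nearby threefolds do have limits in $X$. As Wu [W] observed in his study of limiting linear subspaces, these limiting curves are what the virtual numbers should be understood to count. But a limit can be reducible or multiple, and all the limits might be supported on finitely many curves. This leads to two questions. Does a given quintic, for example one defined over $\mathbb Q$, contain infinitely many rational curves, and do they escape from every surface? Does the number of actual curves grow exponentially?

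We answer both questions for all quintics in one Zariski open set. Let $N_X(d)$ be the number of rigid rational curves of degree at most $d$ in $X$. *There is a nonempty Zariski open set $U$ of quintics, defined over $\mathbb Q$, such that on every $X$ in $U$ the rigid rational curves are Zariski dense, and*
$$c\cdot 9^{d/5}\le N_X(d)\le 5^{5d+2}$$
*for some $c>0$ and all large $d$.* The precise statement is Summary/Theorem 4.1. In particular, the conclusion holds for 100% of the quintics over $\mathbb Q$.

A simple example shows where the curves come from. Vainsencher [V] discovered that a general quintic has plane sections with six nodes. Such a section is rational, and we can string copies of its normalization into a chain, passing from one copy to the next through a node. Pass $k$ times through one node and then $l$ times through another. The resulting stable map has a first order deformation exactly when
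$$(k+1)(l+1)=\theta kl,$$
where $\theta$ depends on $X$ and on the two nodes. Usually this equation has no solution in positive integers. It does have $p$-adic solutions, and positive integers $l$ approximate them. For such $l$ the obstruction to smoothing the chain is a $p$-adic power series $a_1t+a_2t^2+\cdots$ with $a_1$ very small. If $a_2$ is a unit, the series has a second zero near $t=0$, and this zero is a new irreducible rational curve. The main point of the proof is that one open condition on $X$ controls $a_2$ for infinitely many chains at once.

To our knowledge, the exponential lower bound is new even for very general $X$. Zariski density for very general $X$ follows from the theorem of [Cl] on the Griffiths group, but we know of no earlier proof that all members of a Zariski open set contain infinitely many rational curves. Special quintics, such as the Fermat quintic [AK], contain families of lines. Further existence theorems for very general $X$ can be found in [R].

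Several ideas come from earlier work. Pandharipande noticed that chains covering Vainsencher's curves contribute to the virtual numbers; see [CK, §9.2]. Bryan, Katz and Leung [BKL] computed the contribution of the chains covering a curve with one node. Lifting stable maps from characteristic $p$ is the method by which Bogomolov, Hassett and Tschinkel [BHT] and Li and Liedtke [LL] treated individual K3 surfaces, a program completed in [CGL]. Their new curves come from jumps of the Picard number, which are not available here. The treatment of $l$ as a $p$-adic variable, after an embedding provided by Cassels [Ca], is modeled on the proof of the Skolem–Mahler–Lech theorem.

The paper is arranged as follows. In Section 1 we attach an obstruction series to each node of a chain, and show that its terms of low order depend only on nearby nodes (Theorem 1.4). In Section 2 we find formulas for the terms of first and second order, and prove that they are nondegenerate for a general quintic (Theorem 2.8). In Section 3 we smooth chains over $\mathbb Z_p$ (Theorem 3.4) and prove density. Section 4 collects the results, and Section 5 contains applications and examples.

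## 1. Chains and their obstruction series

In this section we describe the deformations of a chain by one equation for each node. Throughout, $R$ is a Noetherian domain of characteristic zero in which $11!$ is invertible.

Let $x_0,x_1,x_2,y_1,y_2$ be coordinates on $\mathbb P^4$, and let $P$ be the plane $y_1=y_2=0$. We write the equation of $X$ as
$$F=F_0(x)+y_1F_1(x)+y_2F_2(x)+(\text{terms of degree}\ge2\text{ in }y).$$
The integers $\pm1,\dots,\pm6$ will be called *letters*.

A *marked quintic* over $R$ consists of $F$, a morphism $\nu:\mathbb P^1_R\to C=X\cap P$, and twelve disjoint sections $z_h$ of $\mathbb P^1_R$ indexed by the letters, with $\nu(z_h)=\nu(z_{-h})=q_h$. We impose three conditions on every geometric fiber. The first two are:

(a) $C$ is an integral plane quintic with six ordinary nodes $q_1,\dots,q_6$, and $\nu$ is its normalization.

(b) Neither $x_0$ nor $F_1$ vanishes at a node. In particular, $X$ is smooth along $C$.

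Values at $q_h$ or $z_h$ are always taken after dividing by the appropriate power of $x_0$. Let $L=\nu^*\mathcal O(1)$ and $V=H^0(L)^{\oplus 2}$, a module of rank $12$. For $s=(s',s'')$ in $V$, put
$$\lambda_h(s)=(F_1s'+F_2s'')(z_h),\qquad \mu_h(s)=s''(z_h).$$
The third condition is:

(c) The twelve functionals $\lambda_h$ form a basis of $V^*$.

We denote the dual basis of $V$ by $(s_h)$.

The differential of $F_0$ vanishes along $\nu$ only at the $z_h$, and simply there. It therefore gives an isomorphism
$$dF_0:N_{\nu/P}\xrightarrow{\ \sim\ }L^5\Big(-\sum z_h\Big).\tag{1.1}$$
Hence the normal bundle $N$ of $\nu$ in $X$ is the subsheaf of $L^{\oplus2}$ on which all the $\lambda_h$ vanish. By (c),
$$H^0(N\otimes I)=H^1(N\otimes I)=0\quad\text{for every $R$-module }I.\tag{1.2}$$

A *word* is a sequence of letters $w=h_1\cdots h_n$ with $h_{j+1}\ne-h_j$. Take copies $T_0,\dots,T_n$ of $\mathbb P^1$, and glue $z_{h_j}\in T_{j-1}$ to $z_{-h_j}\in T_j$ to form the $j$-th node of a chain $T_w$. Applying $\nu$ to each copy gives an unramified stable map
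$$f_w:T_w\to C\subset X$$
of genus zero and degree $5(n+1)$.

Let $A=R\oplus\mathfrak m$ be a finite $R$-algebra with $\mathfrak m$ a nilpotent ideal. A *relaxed deformation* of $f_w$ over $A$ consists of:

- a flat deformation $\mathcal T$ of $T_w$ and a morphism $\pi:\mathcal T\to P$ deforming $f_w$;
- sections $y_1,y_2$ of $\mathfrak m\cdot\pi^*\mathcal O(1)$, defined away from the nodes, with $F(\pi,y_1,y_2)=0$.

We require that $y_2/x_0-\epsilon_j\chi_j$ be regular at the $j$-th node for some $\epsilon_j\in\mathfrak m$. Here $\chi_j$ is the function on a punctured neighborhood of the node which is $0$ along $T_{j-1}$ and $1$ along $T_j$.

The *jump* $\epsilon_j$ is unique, because a regular function has the same constant term in its Laurent expansions along the two branches. By (b), $y_1$ is determined near a node by $\pi$ and $y_2$, and it is regular if $y_2$ is. Thus the relaxed deformations with all jumps zero are exactly the deformations of $f_w$ as a map to $X$.

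Fix formal coordinates $\xi,\eta$ on $P$ at each $q_i$ such that $F_0/x_0^5=-\xi\eta$. The map $\pi$ embeds the completion of $\mathcal T$ at the $j$-th node in this formal plane. The image has a unique equation of the form
$$(\xi-\varphi_2(\eta))(\eta-\varphi_1(\xi))=u_j,\tag{1.3}$$
where $u_j$ and the coefficients of the power series $\varphi_1,\varphi_2$ lie in $\mathfrak m$. This follows by induction on the order of nilpotence of $\mathfrak m$, using
$$R[[\xi,\eta]]=(\xi\eta)\oplus\xi R[[\xi]]\oplus\eta R[[\eta]]\oplus R.$$
We call the $u_j$ the *parameters* of the relaxed deformation.

**Theorem 1.4.** *For any $u_1,\dots,u_n$ in $\mathfrak m$ there is a unique relaxed deformation of $f_w$ with these parameters. Its jumps are given by power series $\epsilon_j\in R[[u_1,\dots,u_n]]$ without constant term, which have the following properties.*

(1) *They are compatible with change of the base ring $R$.*

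(2) *The universal deformation ring of $f_w:T_w\to X$ is $\Lambda_w=R[[u]]/(\epsilon_1,\dots,\epsilon_n)$. The $j$-th node persists exactly along $u_j=0$.*

(3) *If $j<i$, then setting $u_i=0$ in $\epsilon_j$ gives the corresponding series for the word $h_1\cdots h_{i-1}$. If $j>i$, it gives the corresponding series for $h_{i+1}\cdots h_n$.*

*Proof of Theorem 1.4.* Let $I\subset\mathfrak m$ be an ideal with $\mathfrak mI=0$. By induction, it suffices to show that a relaxed deformation over $A/I$ has a unique lift to $A$ with prescribed parameters.

We use the standard deformation theory of an unramified map from a nodal curve to a smooth scheme. Lifts exist locally, have no automorphisms, and differ by sections of the normal sheaf tensored with $I$. Away from the nodes this sheaf is $N\otimes I$.

Near the $j$-th node we may lift three things independently: the pair $(\mathcal T,\pi)$, the regular function $y_2/x_0-\epsilon_j\chi_j$, and the jump $\epsilon_j$. Together they determine $y_1$. Two lifts of $(\mathcal T,\pi)$ differ by a change of the equation (1.3), and every change of $u_j$ by an element of $I$ occurs. The changes that fix $u_j$ are the changes of $\varphi_1$ and $\varphi_2$. These are arbitrary normal vector fields in $P$ along the two branches, with no matching condition. Since $\epsilon_j$ is free, $y_2$ can also be changed arbitrarily on each branch. By (b), the functions $x_1/x_0,x_2/x_0,y_2/x_0$ are étale coordinates on $X$ at the node.

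It follows that the local lifts with prescribed parameters form a torsor under the direct sum of one copy of $N\otimes I$ on each $T_j$. By (1.2) there is a unique global lift.

Taking $A=R[[u]]/(u)^m$ for all $m$ defines the series $\epsilon_j$. Uniqueness gives (1), and (2) follows from the definitions and (1.3).

If $u_i=0$, then (1.3) factors, and $\mathcal T$ is the union of two flat subcurves meeting along a section. On each of them $y_1$ and $y_2$ are regular at that section. We obtain relaxed deformations of the two shorter chains, with the same parameters and jumps. This proves (3). ∎

Property (3) will be used in the following form. A monomial occurs in $\epsilon_j$ only if the indices of its variables, together with $j$, form an interval. Its coefficient can be computed in the subword supported on that interval.

## 2. Formulas for the obstructions

We now compute the linear terms of the $\epsilon_j$ and extract an invariant from their quadratic terms.

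The Poincaré residue identifies $\omega_C$ with $\mathcal O_C(2)$. Let $\omega$ be the differential corresponding to $x_0^2$, and put
$$\rho_h=\frac{\operatorname{Res}_{z_h}\nu^*\omega}{F_1(q_h)}.$$
The $\rho_h$ are units, and $\rho_{-h}=-\rho_h$. For $s,\tilde s\in V$, the differential $(s'\tilde s''-s''\tilde s')x_0^{-2}\nu^*\omega$ has at most simple poles, all among the $z_h$. The residue theorem gives
$$\sum_h\rho_h\lambda_h(s)\mu_h(\tilde s)=\sum_h\rho_h\lambda_h(\tilde s)\mu_h(s).\tag{2.1}$$
In particular, $B(g,h)=\rho_g\mu_g(s_h)$ is symmetric in $g$ and $h$. We set
$$b_{gh}=B(-g,h),\qquad b_h=b_{hh},\qquad E_j=\rho_{-h_j}\epsilon_j.$$

**Proposition 2.2.** *To first order, the restriction of $(y_1,y_2)$ to $T_j$ is*
$$\sigma_j=u_js_{-h_j}+u_{j+1}s_{h_{j+1}},$$
*and*
$$E_j=b_{h_{j-1}h_j}u_{j-1}-2b_{h_j}u_j+b_{h_jh_{j+1}}u_{j+1}+O(u^2).$$
*Terms containing $u_0$ or $u_{n+1}$ are omitted. Moreover, each $s_h+s_{-h}$ is a pair of linear forms on $P$.*

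*Proof of Proposition 2.2.* Over the fraction field of $R$, the pairs of linear forms make up a six-dimensional subspace of $V$, on which $\lambda_h=\lambda_{-h}$ for all $h$. This subspace must be the span of the $s_h+s_{-h}$, which proves the last assertion. In particular, $\mu_h$ and $\mu_{-h}$ agree on $s_h+s_{-h}$, so
$$B(h,h)+B(-h,-h)=-2b_h.$$

Now assume $\mathfrak m^2=0$. Along the branch $\eta=0$ of the $j$-th node, (1.3) gives $\xi\eta=u_j+\xi\varphi_1(\xi)$. The equation $F=0$ becomes
$$F_1y_1+F_2y_2=u_j+\xi\varphi_1(\xi),$$
and similarly along the other branch. Hence $(y_1,y_2)$ is regular on each $T_j$, and $\lambda_h$ takes on it the value of the parameter of the node attached at $z_h$. If no node is attached at $z_h$, the value is $0$, because $dF_0$ vanishes at $q_h$. This gives the formula for $\sigma_j$.

Finally, to first order $\epsilon_j=\mu_{-h_j}(\sigma_j)-\mu_{h_j}(\sigma_{j-1})$. Substitution gives the formula for $E_j$. ∎

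Let $E_j^{(2)}$ be the quadratic part of $E_j$, and consider the cubic form
$$S_w(u)=\sum_ju_jE_j^{(2)}(u).$$
By Theorem 1.4(3), there are coefficients depending only on the indicated subwords such that
$$\begin{aligned}S_w=\sum_j\Big(&\gamma_0(h_j)u_j^3+\gamma_1(h_{j-1}h_j)u_{j-1}u_j^2+\gamma_2(h_{j-1}h_j)u_{j-1}^2u_j\\&+\gamma_3(h_{j-2}h_{j-1}h_j)u_{j-2}u_{j-1}u_j\Big).\end{aligned}\tag{2.3}$$
Terms containing an index less than $1$ are omitted. It follows that
$$\Pi_g^+(k)=S_{g^k}(1,2,\dots,k),\qquad \Pi^-_h(l)=S_{h^l}(l,\dots,2,1)$$
are polynomials of degree at most four with coefficients in $R$. Indeed, each is a sum of consecutive values of one cubic polynomial. The omitted terms cause no exception, since they would contain the factor $0$.

Assume now that all $b_{gh}$ with $h\ne-g$ are units, and put
$$\theta_{gh}=\frac{b_{gh}^2}{b_gb_h}.$$
Let $|g|\neq|h|$. Along a block of equal letters, a solution of the linearized equations is an arithmetic progression. Suppose that a block of $g$'s is followed by a block of $h$'s, and that the solution has the values $\alpha,\beta$ where the blocks meet. Then it reads
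$$\dots,\ \alpha-2\delta,\ \alpha-\delta,\ \alpha,\ \beta,\ \beta-\delta',\ \beta-2\delta',\ \dots$$
with
$$\delta=\frac{b_{gh}}{b_g}\beta-\alpha,\qquad\delta'=\frac{b_{gh}}{b_h}\alpha-\beta.\tag{2.4}$$
The terms of (2.3) that involve both blocks add up to
$$J=S_{gghh}(\alpha-\delta,\alpha,\beta,\beta-\delta')-S_{gg}(\alpha-\delta,\alpha)-S_{hh}(\beta,\beta-\delta').$$
Regarding $\alpha$ and $\beta$ as variables, we define a homogeneous rational function of degree three,
$$\Theta_{gh}=\delta^3\,\Pi_g^+(\alpha/\delta)+J+\delta'^{\,3}\,\Pi_h^-(\beta/\delta').\tag{2.5}$$
If we normalize by $\delta=1$ and $\alpha=\tau$, then
$$\delta'=\frac{b_g}{b_{gh}}\big((\theta_{gh}-1)\tau-1\big),\tag{2.6}$$
and $\delta'\Theta_{gh}$ is a polynomial in $\tau$ of degree at most five.

Let $Z=\{0,\frac12,\frac23,\dots,\frac78,1\}$.

**Definition 2.7.** A marked quintic over $R$ is *nondegenerate* if the following hold.

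(N1) $b_{gh}$ is a unit whenever $h\ne-g$.

(N2) $(2-\zeta')\theta_{gh}-(2-\zeta)\theta_{ge}$ is a unit whenever $\zeta,\zeta'\in Z$, $h,e\neq-g$ and $|h|\ne|e|$.

(N3) Whenever $|g|\ne|h|$, some $2\times2$ minor of the coefficient matrix of the two polynomials $\delta'\Theta_{gh}$ and $\delta'$ in $\tau$ is a unit.

Over a field, (N3) says that $\Theta_{gh}$ is not a constant multiple of $\delta^3$.

**Theorem 2.8.** *Let $F_0,\nu,z_h$ be defined over a field $k_0$ of characteristic zero. Assume that (a) holds and that $x_0$ vanishes at no node. Let $F$ be the generic quintic restricting to $F_0$, and let $K$ be the field generated over $k_0$ by its coefficients. Then these data form a nondegenerate marked quintic over $K$.*

*Proof of Theorem 2.8.* By Bézout's theorem, no three nodes are collinear. Using products of lines, we can therefore prescribe arbitrarily the values at the nodes of a form of degree three or four.

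Put $D_i=z_i+z_{-i}$. The equation $\ell_{ij}$ of the line through $q_i$ and $q_j$ has divisor $D_i+D_j+o_{ij}$ on $\mathbb P^1$. The point $o_{ij}$ lies over none of the other four nodes.

We will specialize $F$. Divide the nodes in any way into two triples, and number them $1,2,3$ and $4,5,6$. Choose $F^*$ over $k_0$, restricting to $F_0$, with
$$F_1^*(q_i)=1\ \text{ for all }i,\qquad F_2^*(q_i)=0\ \ (i\le3),\qquad F_2^*(q_i)=1/c_i\ \ (i\ge4),$$
where the $c_i$ are general. If all $\lambda_h$ vanish on $(s',s'')$, then $s'$ has six zeros and so vanishes, and then the same is true of $s''$. Thus (b) and (c) hold for $F^*$, and hence for $F$.

For $|h|\ge4$ we have, at $F^*$,
$$s_h=(0,s),\qquad \operatorname{div}s=D_4+D_5+D_6-z_h.\tag{2.9}$$
Consequently
$$b_h=0\quad\text{and}\quad b_{gh}\ne0\qquad\text{at $F^*$, for }|g|\le3<|h|.\tag{2.10}$$
We claim that also
$$b_g\neq0\qquad\text{at $F^*$, for }|g|\le3.\tag{2.11}$$

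Say $|g|=1$. The first component $r$ of $s_g$ has divisor $D_2+D_3+z_{-g}$. The second component is $-\sum_{i=4}^6c_ir_i$, where $r_i\in H^0(L)$ agrees with $r$ on $D_i$ and vanishes on the other two of $D_4,D_5,D_6$. Since the $c_i$ are general, it is enough to show that some $r_i(z_{-g})$ is nonzero.

Suppose $r_4(z_{-g})=0$. Then the rational function $(r/r_4)(\ell_{56}/\ell_{23})$ has divisor $o_{56}-o_{23}$, and it takes the same value at $z_4$ and $z_{-4}$. It is therefore constant, so $o_{56}=o_{23}$. In the same way, $r_5(z_{-g})=0$ implies $o_{46}=o_{23}$. If both hold, then $\ell_{46}$ and $\ell_{56}$ both vanish on $D_6+o_{56}$. But these forms generate the ideal of $q_6$, whose inverse image under the immersion $\nu$ is $D_6$. This contradiction proves (2.11).

Since the division into triples was arbitrary, (2.10) and (2.11) give (N1).

For (N2), we may assume $|h|\ne|g|$ after interchanging $h$ and $e$. Choose the triples so that $|g|,|e|\le3<|h|$. The ratio
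$$\frac{\theta_{ge}}{\theta_{gh}}=\frac{b_{ge}^2\,b_h}{b_e\,b_{gh}^2}$$
is a nonzero element of $K$ which is regular and vanishes at $F^*$. It is therefore not constant, and (N2) follows.

For (N3) we need a lemma, whose proof is postponed. Let $G(x)$ be a cubic over $k_0$ with $G(q_1)=1$ which vanishes at the other nodes. Replacing $F$ by $F+y_2^2G$ does not change the $\lambda_h$, $s_h$ or $\rho_h$. We write $\Delta$ for the change that it makes in any other quantity.

**Lemma 2.12.** *Let $\kappa(s)=\mu_1(s)^3-\mu_{-1}(s)^3$. For every word $w$ of length $n$,*
$$\Delta S_w=-\rho_1\sum_{j=0}^n\kappa(\sigma_j).$$

Define
$$Q_e(k)=\sum_{j=0}^{k-1}\kappa\big(j(s_e+s_{-e})+s_e\big).$$
Since $\mu_1$ and $\mu_{-1}$ agree on $s_e+s_{-e}$, this is a polynomial in $k$ of degree at most three, without constant term. By the lemma, the changes in the three terms of (2.5), divided by $-\rho_1$, are
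$$\delta^3Q_g(\alpha/\delta)+\kappa(\alpha s_{-g}),\qquad \kappa(\alpha s_{-g}+\beta s_h)-\kappa(\alpha s_{-g})-\kappa(\beta s_h),\qquad \kappa(\beta s_h)+\delta'^{\,3}Q_{-h}(\beta/\delta').$$
Write $Q_{-h}(l)=p_1l+p_2l^2+p_3l^3$. Adding the three expressions gives
$$-\frac{\Delta\Theta_{gh}}{\rho_1}=\delta^3Q_g(\alpha/\delta)+\kappa(\alpha s_{-g}+\beta s_h)+\big(p_1\beta\delta'^{\,2}+p_2\beta^2\delta'+p_3\beta^3\big).\tag{2.13}$$

Suppose that $\Theta_{gh}\in K\delta^3$. The substitution $F\mapsto F+y_2^2G$ induces an automorphism of $K$ fixing the $b$'s. So (2.13) equals $c\,\delta^3$ for some $c\in K$.

Number the nodes so that $|g|\le3$ and $|h|=4$. Let $\mathcal O\subset K$ be the local ring of $F^*$ in the space of quintics restricting to $F_0$. The $p_i$ lie in $\mathcal O$. By (2.11), so do the coefficients of $\delta$ and of the first two terms on the right of (2.13). Setting $(\alpha,\beta)=(1,0)$ shows that $c\in\mathcal O$. Hence the expression in parentheses also has coefficients in $\mathcal O$.

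Its coefficients of $\alpha^2\beta$ and $\alpha\beta^2$ are
$$p_1\,b_{gh}^2/b_h^2\qquad\text{and}\qquad(p_2-2p_1)\,b_{gh}/b_h.$$
By (2.10), we conclude that $p_1=p_2=0$ at $F^*$.

We show that this is impossible. At $F^*$ put
$$a=\mu_1(s_{-h}),\qquad\bar a=\mu_{-1}(s_{-h}),\qquad m=\mu_{\pm1}(s_h+s_{-h}).$$
By (2.9), $s_{-h}=(0,s)$ with $\operatorname{div}s=D_5+D_6+z_h$, and $s_h+s_{-h}$ is a nonzero multiple of $(0,\ell_{56})$. Hence $a$, $\bar a$ and $m$ are nonzero. Also $a\ne\bar a$, because $s/\ell_{56}$ has degree one and so separates $z_1$ from $z_{-1}$.

Summing $(jm+a)^3-(jm+\bar a)^3$ over $0\le j<l$ gives
$$p_2=\tfrac32(a-\bar a)\,m\,(a+\bar a-m),$$
$$p_1=(a-\bar a)\big(\tfrac12m^2-\tfrac32m(a+\bar a)+a^2+a\bar a+\bar a^2\big).$$
If $p_2=0$, then $m=a+\bar a$, and then $p_1=-(a-\bar a)a\bar a\ne0$. This proves (N3).

It remains to prove Lemma 2.12. Work over $A=K[u]/(u)^3$, and let $I=(u)^2/(u)^3$. Start with the universal relaxed deformation for $F$. We correct it by terms in $I$ to obtain the one for $F+y_2^2G$.

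On $T_j$ the equation acquires the error $G\,(\sigma_j'')^2$. Put
$$\tau_j=-\sum_hG(q_h)\,\mu_h(\sigma_j)^2\,s_h\ \in V\otimes I.$$
Then $F_1\tau_j'+F_2\tau_j''+G(\sigma_j'')^2$ vanishes at every $z_h$. By (1.1), it equals $-dF_0(n_j)$ for a section $n_j$ of $N_{\nu/P}\otimes I$.

As in the proof of Theorem 1.4, the $n_j$ define a change of $(\mathcal T,\pi)$ that preserves the parameters. This change does not affect the sheaf $\mathfrak m\cdot\pi^*\mathcal O(1)$, which depends only on the reduction modulo $I$. Make this change, and add $\tau_j$ to $(y_1,y_2)$ on $T_j$. The result is a relaxed deformation for $F+y_2^2G$, and
$$\Delta E_j^{(2)}=\rho_{-h_j}\mu_{-h_j}(\tau_j)+\rho_{h_j}\mu_{h_j}(\tau_{j-1}).$$
Regard this as an identity of quadratic forms. Multiply by $u_j$, sum over $j$, and apply (2.1):
$$\Delta S_w=\sum_{j,h}\rho_h\lambda_h(\sigma_j)\mu_h(\tau_j)=\sum_{j,h}\rho_h\lambda_h(\tau_j)\mu_h(\sigma_j)=-\sum_{j,h}\rho_hG(q_h)\mu_h(\sigma_j)^3.$$
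Only $h=\pm1$ contribute. This proves Lemma 2.12 and completes the proof of Theorem 2.8. ∎

## 3. Smoothing chains over $\mathbb Z_p$

In this section we fix a prime $p\ge13$ and a nondegenerate marked quintic over $\mathbb Z_p$, and we assume that $X$ is smooth over $\mathbb Q_p$. Congruences are modulo $p$ unless another modulus is given.

Let $w$ be a word of length $n\geq1$. By (N1) and Proposition 2.2, the Jacobian matrix of $E_1,\dots,E_{n-1}$ with respect to $u_2,\dots,u_n$ at the origin is triangular and invertible. We can therefore solve these equations for the $u_j$ as power series in $t=u_1$,
$$u_j=\psi_jt+O(t^2).$$
Substituting in $E_n$, we get
$$\Lambda_w=\mathbb Z_p[[t]]/(\Phi_w),\qquad\Phi_w=a_1t+a_2t^2+\cdots.$$
The $\psi_j$ solve the linearized equations with $\psi_1=1$, so they do not change when $w$ is extended on the right. Let $\psi^+(w)$ be the value of $\psi_{n+1}$ obtained by repeating the last letter of $w$. Then
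$$a_1=-b_{h_n}\psi^+(w),\qquad \psi_na_2\equiv S_w(\psi)\pmod{a_1}.\tag{3.1}$$
The first formula is immediate. For the second, compare the coefficients of $t^2$ in
$$\sum_j\psi_jE_j(u(t))=\psi_n\Phi_w(t).$$
The linear parts of the $E_j$ form a symmetric matrix, so they contribute $a_1u_n(t)$ to the left side.

Put $r(w)=\psi^+(w)/\psi_n$. For a word of one letter, $r=2$. If $w$ ends in $g$, the linearized equations give
$$\psi_{n+1}=\frac{b_g}{b_{gh}}\psi^+(w)\ \text{ for the word }wh,\qquad r(wh)=2-\frac{\theta_{gh}}{r(w)}.\tag{3.2}$$
We call $w$ *admissible* if $r(w')$ is congruent to no element of $Z$ for any nonempty initial segment $w'$ of $w$. Since $0\in Z$, induction shows that all these $r(w')$ are defined, and that all the $\psi_j$ and $\psi^+(w')$ are units.

**Lemma 3.3.** *There are at least $12\cdot9^{n-1}$ admissible words of length $n$.*

*Proof.* All twelve letters are admissible. Let $w$ be admissible and end in $g$. If neither $wh$ nor $we$ is admissible, then (3.2) gives $\theta_{gh}\equiv(2-\zeta)r(w)$ and $\theta_{ge}\equiv(2-\zeta')r(w)$ for some $\zeta,\zeta'\in Z$. By (N2), $|h|=|e|$. So at most two of the eleven extensions of $w$ fail to be admissible. ∎

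**Theorem 3.4.** *Let $v$ be an admissible word of length $n$ ending in $g$, and let $|h|\ne|g|$. There is a $k$ with $1\le k\le7$ having the following property. For every $m\ge1$ there is a positive integer $l\le2p^m$ such that, for*
$$w=v\,g^kh^l,$$
*the series $\Phi_w$ has a zero in $\mathbb Z_p$ of valuation $m$. This zero defines an irreducible rigid rational curve $\Gamma(v,m)$ in $X$ over $\mathbb Q_p$, of degree $5(n+k+l+1)$, whose stable reduction is $f_w$ modulo $p$.*

*Proof of Theorem 3.4.* We first choose $k$. Put $\delta=\psi^+(v)-\psi_n$. It is a unit because $1\in Z$. When $v$ is continued by $g$'s, the values are
$$\psi_n+i\delta=i\psi_n\Big(r(v)-\frac{i-1}i\Big),$$
and these are units for $1\le i\le8$.

For $1\le k\le7$, let $\alpha=\psi_n+k\delta$, and let $\beta=b_g(\alpha+\delta)/b_{gh}$ be the next value in the word $vg^kh$. Define $\delta'$ by (2.4). We have
$$S_{vg^k}(\psi)=\delta^3\big(\Pi_g^+(\alpha/\delta)+c\big)$$
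with $c\in\mathbb Z_p$ independent of $k$. Indeed, when $k\ge1$ is increased by one, the new terms of (2.3) involve only the letters $ggg$. They add up to $\delta^3$ times the corresponding increment of $\Pi_g^+$.

Consider the two polynomials $\delta'$ and $\delta'\Theta_{gh}+c\delta'$ in $\tau$, normalized as in (2.6). By (N3), both are nonzero modulo $p$. Their degrees are at most one and five. As $k$ runs from $1$ to $7$, the ratio $\tau=\alpha/\delta$ takes seven distinct values modulo $p$. Hence we can fix $k$ so that
$$\delta'\quad\text{and}\quad\Theta_{gh}(\alpha,\beta)+c\,\delta^3\quad\text{are units.}\tag{3.5}$$

Next we let $l$ vary. Put $l_0=\beta/\delta'\in\mathbb Z_p$. For $w=vg^kh^l$, the values of $\psi$ on the last block are $\beta,\beta-\delta',\dots,\beta-(l-1)\delta'$. By (3.1),
$$a_1=b_h\delta'(l-l_0).$$
If $l\not\equiv l_0$, then $a_1$ is a unit, and $\Phi_w$ has no nonzero root in $p\mathbb Z_p$.

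If $l\equiv l_0$, the values on the last block are congruent to $l\delta',\dots,2\delta',\delta'$. By (2.3) and (2.5),
$$S_w(\psi)\equiv\Theta_{gh}(\alpha,\beta)+c\,\delta^3.$$
This also holds for $l=1$, because the missing term of $J$ contains the factor $\beta-\delta'\equiv0$. Now (3.1) and (3.5) show that $a_2$ is a unit. By Weierstrass preparation,
$$\Phi_w=(\text{unit})\cdot t\,(t-t_l),\qquad t_l\in p\mathbb Z_p,\quad\operatorname{ord}_pt_l=\operatorname{ord}_p(l-l_0).\tag{3.6}$$

Given $m$, let $l$ be the least positive integer with $\operatorname{ord}_p(l-l_0)=m$. Then $l\le2p^m$. By Grothendieck's existence theorem, the universal deformation of $f_w$ is a stable map over $\Lambda_w$. Setting $t=t_l$ gives a stable map to $X$ over $\mathbb Z_p$, whose special fiber is $f_w$ modulo $p$.

We claim that every node is smoothed in the generic fiber. Certainly $u_1=t_l\ne0$. Suppose $u_j(t_l)=0$ for some $j\ge2$. By Theorem 1.4(3), $t_l$ is then a zero of $\Phi_{w'}$, where $w'$ is the initial segment of length $j-1$. There are two cases.

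- If $w'$ is an initial segment of $vg^k$, then $\psi^+(w')$ is a unit, so $\Phi_{w'}$ has no nonzero root in $p\mathbb Z_p$.
- If $w'=vg^kh^{l'}$ with $1\le l'<l$, then any nonzero root in $p\mathbb Z_p$ has valuation $\operatorname{ord}_p(l'-l_0)$. This differs from $m$ by the minimality of $l$.

Both cases are impossible, which proves the claim.

The generic fiber is therefore a smooth curve of genus zero. Its map to $X$ is an immersion, since being unramified is an open condition. It is birational onto its image $\Gamma(v,m)$, since a cover of curves by $\mathbb P^1$ of degree greater than one is ramified.

Finally, $\Lambda_w$ is the complete local ring of the space of stable maps over $\mathbb Z_p$ at the special fiber. The zero $t_l$ is simple by (3.6), so our curve has no first order deformations over $\mathbb Q_p$. Its normal bundle has rank two, degree $-2$ and no sections. Hence it is $\mathcal O(-1)^{\oplus2}$. ∎

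**Corollary 3.7.** *Over $\overline{\mathbb Q}_p$ we have, for every $n\ge1$,*
$$N_X\big(5(n+2p+8)\big)\ge6\cdot9^{n-1}.$$

*Proof.* Apply Theorem 3.4 with $m=1$ to each admissible $v$ of length $n$. The curve $\Gamma(v,1)$ determines its stable reduction. An isomorphism between two chains over $X$ is the identity on each copy of $\mathbb P^1$, since $\nu$ is birational. So the reduction determines $w$ up to reversing the chain, and each curve arises from at most two words $v$. Now use Lemma 3.3. ∎

**Proposition 3.8.** *For fixed $v$, the union of the curves $\Gamma(v,m)$, $m\ge1$, is Zariski dense in $X$.*

*Proof of Proposition 3.8.* Keep $h$ and $k$ fixed. As $m\to\infty$, we have $l\to\infty$ and $t_l\to0$.

The sections $s_h$ and $s_{-h}$ of $L^{\oplus2}$ are linearly independent at $z_{-h}$. Indeed, $\lambda_{-h}(s_{-h})=1$, while $\lambda_{-h}(s_h)=0$ and $\mu_{-h}(s_h)\ne0$ by (N1). Since $p\ge13$, we can choose $z\in\mathbb P^1(\mathbb Z_p)$ which is congruent to none of the twelve marked points, and at which $s_h$ and $s_{-h}$ are linearly independent over $\mathbb Q_p$.

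Let $H$ be a hyperplane through $q=\nu(z)$, defined by a linear form in $x$ and transverse to $C$ modulo $p$. There are infinitely many such $H$. After division by a coordinate which is a unit at $q$, the functions $y_1,y_2$ are local coordinates on $X\cap H$ at $q$, over $\mathbb Z_p$.

Fix $j>n+k$, and let $m$ be large. By transversality, the point $z$ of $T_j$ deforms over $\Lambda_w$ to a point mapping into $H$. By Proposition 2.2, this gives a point of $\Gamma(v,m)\cap H$ with coordinates
$$(y_1,y_2)=t_l\,e_j+O(t_l^2),\qquad e_j=\psi_js_{-h}(z)+\psi_{j+1}s_h(z).$$
The vectors $e_j$ do not depend on $m$. They are pairwise nonproportional, because the $\psi_j$ with $j>n+k$ form a nonconstant arithmetic progression.

Let $\Psi$ be a form over $\overline{\mathbb Q}_p$ which vanishes on every $\Gamma(v,m)$. Its restriction to $X\cap H$ is a power series in $y_1,y_2$ with bounded coefficients. Suppose this series is nonzero, with lowest homogeneous part $\Psi_0$. Evaluate at the point above, divide by $t_l^{\deg\Psi_0}$, and let $m\to\infty$. We get $\Psi_0(e_j)=0$ for every $j>n+k$, which is impossible.

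Hence $\Psi$ vanishes on the irreducible surface $X\cap H$. This holds for infinitely many $H$, so $\Psi$ vanishes on $X$. ∎

## 4. Summary of main results

We now pass from $\mathbb Z_p$ to an arbitrary field of characteristic zero. We use the following theorem of Cassels [Ca]. *If $K_0$ is a finitely generated extension of $\mathbb Q$ and $\Sigma\subset K_0^*$ is finite, then for infinitely many primes $p$ there is an embedding $K_0\to\mathbb Q_p$ which maps $\Sigma$ into $\mathbb Z_p^*$.*

**Summary/Theorem 4.1.** *There is a nonempty Zariski open set $U\subset\mathbb P^{125}_{\mathbb Q}$ of smooth quintic threefolds with the following property. Let $\Omega$ be any algebraically closed field of characteristic zero, and let $X\in U(\Omega)$. Then:*

(1) *The union of the rigid rational curves in $X$ is Zariski dense.*

(2) *There is a constant $c>0$, depending on $X$, such that for all large $d$*
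$$c\cdot9^{d/5}\le N_X(d)\le5^{5d+2}.$$

*Proof.* Rational plane quintics form an irreducible family of dimension $14$, whose general member has six nodes. Let $C$ be the generic member. Choose a finitely generated field $k_0$ over which $\nu$ and the $z_h$ are also defined. Theorem 2.8 gives a nondegenerate marked quintic over a finitely generated field $K$.

Consider the variety of pairs consisting of a six-nodal rational plane quintic in $\mathbb P^4$ and a quintic threefold containing it. It is irreducible of dimension $6+14+105=125$. Moving our pair $(C,X)$ by a generic element of $GL_5$ gives its generic point. By (1.2), $C$ is isolated in $X$. Hence the projection of this variety to $\mathbb P^{125}$ is generically finite, and therefore dominant.

Spread the marked quintic out over a finitely generated $\mathbb Z$-algebra $R$ with fraction field $K$. After inverting finitely many elements, we may assume that $11!$ is invertible, that $X$ is smooth over $R$, and that the marked quintic is nondegenerate over $R$. The morphism
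$$GL_5\times\operatorname{Spec}R_{\mathbb Q}\to\mathbb P^{125}_{\mathbb Q}$$
is dominant. Let $U$ be a nonempty open set contained in its image.

Any $X\in U(\Omega)$ is projectively equivalent to the quintic given by a homomorphism $R\to\Omega$. Let $K_0$ be the fraction field of the image of $R$. Apply Cassels' theorem to the nonzero images of a finite set of generators of $R$. We obtain a prime $p\ge13$ and an embedding $K_0\to\mathbb Q_p$ under which $R$ maps to $\mathbb Z_p$. By Theorem 1.4(1), the result is a nondegenerate marked quintic over $\mathbb Z_p$. Corollary 3.7 and Proposition 3.8 now give the lower bound and the density over $\overline{\mathbb Q}_p$.

Rigid curves are isolated points of a moduli space defined over $K_0$, so all of them are defined over $\overline{K_0}$. Their number and their Zariski closure are therefore the same over $\overline{K_0}$, $\overline{\mathbb Q}_p$ and $\Omega$.

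For the upper bound, note that the parametrizations of degree $e$ lie in $\mathbb P^{5e+4}$. The condition of mapping into $X$ consists of $5e+1$ equations of degree five. The parametrizations of a rigid curve are dense in an irreducible component of the solution set. By the refined Bézout theorem [F, §12.3], there are at most $5^{5e+1}$ components. Summing over $e\le d$ completes the proof. ∎

**Question.** Can $U$ be taken to be the set of all smooth quintics? Our argument needs only one nondegenerate six-nodal plane section, while a general quintic has $17{,}601{,}000$ six-nodal rational sections [V], [KP]. We have not been able to exclude a smooth quintic on which all of them degenerate.

## 5. Applications and examples

We first record what Theorem 4.1 says about arithmetic and about limiting curves.

**Corollary 5.1.** *Among quintic forms in five variables with integer coefficients of absolute value at most $T$, a proportion $1-O(1/T)$ define smooth threefolds on which the rigid rational curves over $\overline{\mathbb Q}$ are Zariski dense and grow exponentially in number.*

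*Proof.* The complement of $U$ lies in a hypersurface, and the cone over it contains $O(T^{125})$ of these forms. ∎

**Corollary 5.2.** *Let $X_0$ belong to $U$, and let $\{X_s\}$ be any one-parameter deformation of $X_0$. The limiting rational curves in $X_0$ are not contained in any surface. For large $d$, at least $c\cdot9^{d/5}$ of those of degree at most $d$ are irreducible and occur with multiplicity one.*

*Proof.* A rigid curve has $H^0(N)=H^1(N)=0$. The relative space of stable maps is therefore étale over the base at that curve. ∎

The examples below concern a nondegenerate marked quintic.

**Example 1.** *Chains through one node.* For $w=g^l$ we have $\psi_j=j$, so
$$a_1=-(l+1)b_g.$$
These chains have no first order deformations in characteristic zero, as is assumed in [BKL]. They acquire one modulo $p$ when $p$ divides $l+1$. However, (2.3) gives $\Pi_g^+(-1)=0$, so by (3.1) the coefficient $a_2$ vanishes modulo $p$ as well. This is why we use a second node.

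**Example 2.** *Chains through two nodes.* For $w=g^kh^l$ with $|g|\ne|h|$, we have $\delta=1$ and $\alpha=k$. By (2.6) and (3.1),
$$a_1=-\frac{b_gb_h}{b_{gh}}\Big((k+1)(l+1)-\theta_{gh}\,kl\Big).$$
This is the equation mentioned in the introduction. It vanishes at
$$l_0=\frac{k+1}{(\theta_{gh}-1)k-1}.$$
Over $\mathbb Z_p$, choose $k\ge2$ as in Theorem 3.4 for the word $v=g$, so that the block $g^k$ includes $v$. The resulting rigid curves have degree $5(k+l+1)$, where $l$ runs through better and better integer approximations to $l_0$. By Proposition 3.8, this one sequence of curves is already Zariski dense.

**Remark.** The base $9^{1/5}$ is far smaller than the base, roughly $2000$, of the virtual numbers in [COGP]. The curves we construct are immersed, and we do not prove that they are embedded. Nor do our results decide Clemens' conjecture that a very general quintic contains only finitely many rational curves of each degree; see [JK] for low degrees.
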